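\documentclass[10pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\p}{\partial}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\adj}{adj}

\begin{document}

\title{Singularity Formation from Gevrey Data near Unstable Stratifications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct solutions of the inviscid Boussinesq system on $\R^2$, without force or boundary, that start from rest with a compactly supported temperature of Gevrey class and become singular in finite time. Such a singularity can be triggered by an arbitrarily small Gevrey perturbation of any sufficiently regular Rayleigh--Taylor unstable equilibrium. It occurs at a time that is logarithmic in the size of the perturbation, which is the optimal order. We also prove that the initial data that blow up are dense in $H^\infty(\R^2)$.
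\end{abstract}

\tableofcontents

\section{Introduction}

A heavy fluid resting on a light one is unstable. Elgindi and Pasqualotto \cite{EP} showed that this instability can drive a singularity in the Boussinesq system on $\R^2$, for data of class $C^{1,\alpha}$ with $\alpha$ small. Singularities from $C^\infty$ data have since been obtained by a different method, in which each of infinitely many layers amplifies the next one \cite{CHX,SWZ}. This leaves two questions. How regular can the data be? And does the instability of a \emph{given} equilibrium lead to a singularity from arbitrarily small disturbances?

In this work we pass from $C^\infty$ to a Gevrey class, and we answer the second question positively in that class. Both results come from a way of adding a layer that changes the initial data by an amount that is \emph{exponentially} small in a power of its frequency.

\subsection{The Boussinesq System}
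We consider on $\R^2$ the system
\begin{equation}\label{B}
\p_t u+u\cdot\nabla u+\nabla p=\rho e_2,\qquad \operatorname{div}u=0,\qquad \p_t\rho+u\cdot\nabla\rho=0,
\end{equation}
with vorticity $\omega=\p_1u_2-\p_2u_1$. (In \cite{EP} the two coordinates are exchanged.) It is invariant under the scaling $(u,\rho)\mapsto(\Lambda u,\Lambda^2\rho)(\Lambda t,x)$. Any $u=0$, $\rho=\bar\rho(x_2)$ is an equilibrium, and it is Rayleigh--Taylor unstable if $\bar\rho'<0$ somewhere. If all derivatives of $\bar\rho'$ are bounded, the energy method gives local existence and uniqueness for $(u,\rho-\bar\rho)\in H^m$, $m\ge3$; see \cite{CN} for $\bar\rho=0$.

We say that a solution \emph{forms a point singularity} at $T_*<\infty$ if $(u,\rho-\bar\rho)\in C^1([0,T_*);H^\infty)$,
\[
\limsup_{t\to T_*}\|\nabla\rho(t)\|_{L^\infty}=\infty,\qquad \int_0^{T_*}\|\omega(t)\|_{L^\infty}\,dt=\infty,
\]
and there is $x_*$ such that $\nabla u$ and $\nabla\rho$ are bounded on $[0,T_*)\times\{|x-x_*|\ge r\}$ for every $r>0$.

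\subsection{Statements of the main theorems}
We use the Gevrey norm
\[
\|f\|_{\mathcal G^s}:=\|f\|_{H^3}+\sup_{j\ge0}\ (j!)^{-s}\|\nabla^jf\|_{L^\infty}.
\]

\begin{theorem}\label{thm:1}
There are $s<\infty$ and a compactly supported $\rho_0$ with $\|\rho_0\|_{\mathcal G^s}<\infty$ such that the solution of \eqref{B} with data $(0,\rho_0)$ forms a point singularity in finite time.
\end{theorem}

\begin{theorem}\label{thm:2}
Let $s$ be the same absolute constant. Suppose that $\bar\rho'$ is negative somewhere, and that $\bar\rho'(x_2)=\int e^{ikx_2}\mathfrak m(dk)$ with $\int e^{c\sqrt{|k|}}|\mathfrak m|(dk)<\infty$ for some $c>0$. Then there is $C>0$ with the following property. For every small $\varepsilon>0$ there is an area-preserving rearrangement $\rho_0$ of $\bar\rho(x_2)$, with $\|\rho_0-\bar\rho\|_{\mathcal G^s}\le\varepsilon$, such that the solution with data $(0,\rho_0)$ forms a point singularity at a time $T_*$ satisfying
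\[
C^{-1}\log(1/\varepsilon)\le T_*\le C\log(1/\varepsilon).
\]
\end{theorem}

\begin{remark}
The profiles $-x_2$, $-\tanh x_2$ and $\sin x_2$ are examples; stably stratified regions are allowed. The lower bound on $T_*$ holds for every perturbation of size $\varepsilon$ in $H^3$, since the energy method gives $\frac{d}{dt}n\le C(n+n^2)$ for $n=\|(u,\rho-\bar\rho)\|_{H^3}$. The order of the blow-up time is therefore optimal.
\end{remark}

\begin{theorem}\label{thm:3}
The data $(u_0,\rho_0)$ for which the smooth solution of \eqref{B} has finite maximal lifespan are dense among all data in $H^\infty(\R^2)$ with $\operatorname{div}u_0=0$.
\end{theorem}

\subsection{Remarks on Previous Works}
On domains with boundary, singularities were constructed by Elgindi and Jeong \cite{EJ}, and from smooth data by Chen and Hou \cite{CH}. The first result on $\R^2$ is \cite{EP}. Cascades of layers were developed by C\'ordoba, Mart\'inez-Zoroa and their collaborators \cite{CM,CLM}. For \eqref{B} they gave blow-up with a H\"older force \cite{CLM}, and Alp\"oge and Buckmaster \cite{AB} made the force smooth. Blow-up from smooth data without force was then obtained for the 3d Euler equations \cite{OAI,ABC}.

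The closest results to ours are the following two. X.~Chen, H.~Hou and Xiang \cite{CHX} proved blow-up for \eqref{B} on $\mathbb T^2$ from $C^\infty$ data. Shao, Wei and Zhang \cite[Theorem 1.4]{SWZ} extended this to $\R^2$: for every $u_0\in H^\infty$ there is $\rho_0\in C_c^\infty$, small in $L^\infty$, that produces blow-up in an arbitrarily short time. We know these two proofs through the accounts in \cite{SWZ,BCH}, which treat axisymmetric Euler flows. As far as we know, these works do not give Gevrey data, smallness of all derivatives near a prescribed unstable equilibrium, or density in $H^\infty$.

We borrow several ideas. From \cite{OAI} (see the exposition \cite{Z}) we take the inversion of the linearized equation as a boundary value problem in time under a one-sided bound on the pressure Hessian, and the lopsided wave profiles that preserve this bound. The mixed endpoint conditions that keep the fluid initially at rest appear in \cite{SWZ,BCH}. Starting a new step when the vorticity of the last layer returns to zero is the device of \cite{CHX}.

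\subsection{Broad description of the ideas}
A layer of frequency $\lambda$ can be made very small at $t=0$, because it grows exponentially. But it generates, through the nonlinearity, a slowly varying correction whose size is only a negative power of $\lambda$. A boundary value problem in time will in general carry that correction back to $t=0$, and this obstructs Gevrey regularity. In \cite{BCH} the effect is reduced by solving for some of the modes forward in time. We deal with it as follows.

\subsubsection{A long period of rest}
Each step starts from an unstable stratification that stays almost motionless for $L$ growth times, where all other scales are powers of $L$. During this period the linearized operator is almost self-adjoint. We solve for its slowly growing modes forward in time and for its fast modes backward. This gives a right inverse in an exponentially weighted space, with no need for a spectral gap. \emph{Every} correction is then of size $e^{-\gamma L}$ at $t=0$, and no high-order expansion is required.

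\subsubsection{An abrupt return to rest}
The new layer must in turn become horizontal and motionless. This has to happen within a bounded number of growth times, or the weighted estimate is lost. We steer the layer with two auxiliary ones. The first is fast and weak, and the second is slow and strong.

\subsubsection{Localizing the Hessian bound}
We glue right inverses with a cutoff in phase space. The one-sided Hessian bound is then needed along a single trajectory only. This allows stable regions in Theorem~\ref{thm:2} and arbitrary background flows in Theorem~\ref{thm:3}.

\subsection{Organization of the paper}
Section~\ref{sec:model} sets up the problem and Section~\ref{sec:ode} solves the steering problem. Section~\ref{sec:lin} treats the linearized operator. In Section~\ref{sec:nl} we add one layer. In Section~\ref{sec:con} we iterate and prove Theorems~\ref{thm:1} and~\ref{thm:2}. Theorem~\ref{thm:3} is proved in Section~\ref{sec:dense}.

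\section{Derivation of the fundamental model}\label{sec:model}

We write $\{f,h\}=\p_1f\p_2h-\p_2f\p_1h$ and $J(v_1,v_2)=(v_2,-v_1)$, so that $A^{-T}Jv=JAv/\det A$. The Leray projection onto $L^2_\sigma$ is $\PP$. We set $\cR=\nabla|D|^{-1}$, so that $\cR\cdot{}=|D|^{-1}\operatorname{div}$ and $\cR\times{}=|D|^{-1}\operatorname{curl}$.

\subsection{The Lagrangian system}
Fix a function $\varrho(a)$ of the label $a\in\R^2$, and let $g=\nabla\varrho$. We look for a map $X(t,a)$ with $u\circ X=\dot X$ and $\rho\circ X=\varrho$. The initial map $X(0)$ is part of the unknown. With $F=\nabla X$, the system \eqref{B} says that $\det F=1$ and that $F^T(\ddot X-\varrho e_2)$ is a gradient. That is,
\[
\cE(X):=|D|^{-1}\Big(\{X_1,X_2\}-1,\ \{\ddot X_1,X_1\}+\{\ddot X_2-\varrho,X_2\}\Big)=0.
\]
If $\cE(X)=0$ and $X-\id\in C^2_tH^\infty$, then $X(t)$ is a proper local diffeomorphism of $\R^2$, hence a global one, and we recover a solution of \eqref{B}.

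We have $\cE(X+\eta)=\cE(X)+\cL\eta+\cN(\eta,\eta)$, where
\begin{gather}
\cL\eta=\Big(\cR\cdot(\adj F)\eta,\ \ \cR\times F^T(\ddot\eta+H^T\eta)\Big),\qquad H:=(e_2\otimes g-\ddot F)F^{-1},\label{L}\\
\cN(\eta,\tilde\eta)=|D|^{-1}\Big(\{\eta_1,\tilde\eta_2\},\ \{\ddot\eta_1,\tilde\eta_1\}+\{\ddot\eta_2,\tilde\eta_2\}\Big).\notag
\end{gather}
For an exact solution, $H$ is the pressure Hessian. Since $F^TH^T=g\otimes e_2-\ddot F^T$, the operator $\cL$ is linear in the entries of $F,\dot F,\ddot F,g$, which we call its \emph{coefficients}. It makes sense even if $F$ and $g$ are not gradients.

\subsection{Controlled and ready maps}
Let $\cX$ be the space of $\eta\in C^2([0,T];L^2)$ with $\dot\eta(0)=0$. Let $\cY$ be the space of pairs $(f_1,f_2)\in C^2([0,T];L^2)\times C([0,T];L^2)$ with $\dot f_1(0)=0$. For $c=\int e^{ik\cdot a}\hat c(dk)$ we put $\|c\|_{A_P}=\int e^{\sqrt{|k|/P}}|\hat c|(dk)$.

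\begin{definition}
A map $X$ with $X-\id\in C^2([0,T];H^\infty)$ and $\dot X(0)=0$ is \emph{$P$-controlled with error $\epsilon$} if:
\begin{enumerate}
\item[(C1)] $T\le P$, $\ \|F\|_{C^2A_P}+\|g\|_{A_P}\le P$, and $\|e^{\sqrt{|D|/P}}\cE(X)\|_{\cY}\le\epsilon$;
\item[(C2)] $\cL:\cX\to\cY$ has a right inverse of norm at most $P$;
\item[(C3)] $\int_0^T(T-t)\mathfrak h(t)\,dt\le\frac14-\frac1P$, where $\mathfrak h(t)=\max_{|\xi|\le1}\xi\cdot H(t,0)\xi\ge0$.
\end{enumerate}
\end{definition}
These conditions weaken as $P$ grows. Shortening the time interval costs only a constant factor in $P$, since elements of $\cY$ can be extended.

The absolute constants $\gamma,\tau_1$ are fixed in Lemma~\ref{lem:steer}, and $\kappa$ in Section~\ref{sec:con}. We also fix $M\ge3$. Throughout, $L$ is large, depending on $M$. Given $t_0\ge0$ and $\nu\ge1$, set
\[
\tau=\nu(t-t_0)-L,\qquad T=t_0+(L+\tau_1)/\nu,\qquad W(t)=e^{\gamma\max(\tau,-L)}.
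\]
We call $[t_0,T]=\{-L\le\tau\le\tau_1\}$ the \emph{window}, and primes denote $\p_\tau$. The norms of $\cX_W$ and $\cY_W$ are those of $\cX$ and $\cY$ with a factor $W(t)^{-1}$ inside the supremum in time. Given a matrix field $F_0(a)$, put
\[
E=FF_0^{-1},\qquad G=\nu^{-2}F_0^{-T}g,\qquad [E]_2=|E|+|E'|+|E''|.
\]

\begin{definition}
The map $X$ is \emph{$L$-ready} at time $t_0$ with rate $\nu\in[1,L^\kappa]$ if it is $L^\kappa$-controlled with error $e^{-L}$ and, with $F_0=F(t_0)$, we have on the window and for all $a$
\begin{equation}\label{R}
[E-I]_2\le L^{-2},\qquad |G|\le M,\qquad |G_1|\le L^{-2},\qquad |G(0)+e_2|\le L^{-2}.
\end{equation}
\end{definition}
Thus a ready fluid is nearly at rest and horizontally stratified, and it is unstable with rate $\nu$ at the label $a=0$.

\subsection{The amplitude equation}
A thin layer through $a=0$ with direction $v$ will replace $E(\tau,0)$ by $E(\tau,0)(I+y(\tau)\,v\otimes Jv)$. Put
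\begin{equation}\label{Z}
b=E(\tau,0)v,\qquad \beta=-G(0)\cdot v,\qquad Z=y''b+2y'b'-\beta ye_2 .
\end{equation}
In Section~\ref{sec:nl} we will see that the layer solves the linearized equation to leading order if $Z\cdot b=0$, and that it lowers $H$ at $a=0$ if $Z\cdot Jb\ge0$. Explicitly, these two conditions are
\begin{equation}\label{ode}
(|b|^2y')'=\beta b_2y,\qquad \Theta:=\beta b_1y-2(b_1b_2'-b_2b_1')y'\ge0.
\end{equation}
We call $(v,y)$ an \emph{admissible wave of size $Q$} if $1\le|v|\le2$ and, on the window, \eqref{ode} holds and $[y]_2\le Qe^{2\gamma\tau}$.

\section{Analysis of the amplitude equation}\label{sec:ode}

In this section the $E_i$ are curves of matrices on $[-L,\tau_1]$, and $G$ stands for the vector $G(0)$.

\begin{lemma}[Steering]\label{lem:steer}
There are absolute constants $\gamma\in(0,\frac12)$, $\tau_1$ and $C_0$ such that the following holds for large $L$. Let $|G+e_2|\le L^{-2}$ and $[E_1-I]_2\le L^{-2}$. One can choose successively admissible waves $(v_i,y_i)$ of size $C_0$ for $E_i$, $i=1,2,3$, where $E_2$ and $E_3$ are any curves with
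\[
[E_{i+1}-E_i(I+y_iv_i\otimes Jv_i)]_2\le L^{-2}.
\]
For the third wave, $b_1\ge\frac12$ on the window, and there is $\tau_\sharp\in[0,\tau_1-1]$ at which
\[
y=1,\qquad y'=0,\qquad b_2=0,\qquad \beta b_1\ge1/C_0 .
\]
\end{lemma}

\begin{proof}
{\bf Step 1: a model equation.} Let $0<\sigma\le1$, $x=e^\theta$, $B=1+(1+\sigma)x$ and $S=\sigma-(1+\sigma)x$. For $\theta_0\le-1$, consider
\begin{equation}\label{ric}
\bar r_\theta=\sigma S-\bar r^2/B^2,\qquad \bar r(\theta_0)=\sigma(1-e^{\theta_0}).
\end{equation}
Write $\bar r=\sigma(1-x)+\sigma^2\zeta$. Then $\zeta(\theta_0)=0$ and
\[
\zeta_\theta=1-x-(1-x+\sigma\zeta)^2/B^2 .
\]
For $\theta<0$ the right side is positive when $\zeta=0$, and it is at most $B^2-1+x\le9x$ when $\zeta\ge0$. Hence $0\le\zeta\le9x$ for $\theta\le0$. On $[0,\frac14]$ we have $-2\le S\le-1$, so $-1\le\bar r\le9\sigma^2-\sigma\theta$ there.

For $\sigma=1$, the solution with $\theta_0=-1$ is positive at $\theta=0$, and hence at some $\theta_*\in(0,\frac18]$. It lies below the solutions with $\theta_0\le -1$. Put $\sigma_*=\theta_*/10$. Then, for an absolute $c>0$ and all $\theta_0\le-1$,
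\begin{equation}\label{signs}
\bar r(\theta_*)\ge c\quad\text{if }\sigma=1,\qquad \bar r(\theta_*)\le-c\quad\text{if }\sigma=\sigma_*.
\end{equation}

Now let $\alpha>0$ be small and $L\ge\alpha^{-10}$. Put $\tau_*=\theta_*/\alpha$, $\tau_1=\tau_*+1$ and $\theta=\alpha\tau$. In the rest of the proof, implied constants do not depend on $\alpha$ or $L$.

{\bf Step 2: the fast wave.} Take $v_1=(1,1)$. Then $b=(1,1)$ and $\beta=1$, up to errors $O(L^{-2})$. The quantity $r=|b|^2y'/y$ solves $r'=\beta b_2-r^2/|b|^2$. Starting from $r(-L)=\sqrt2$, it stays equal to $\sqrt2+O(L^{-2})$. We can therefore take
\[
y_1=\alpha f,\qquad f=e^{(\tau-\tau_*)/\sqrt2}\,(1+O(L^{-1})),\qquad [f]_2=O(f).
\]
Clearly $\Theta>0$. Note that $f=O(1)$, $\int f\,d\theta=O(\alpha)$, and $E_2=I+\alpha f\,(1,1)\otimes(1,-1)+O(L^{-2})$ in $C^2$.

{\bf Step 3: the slow wave.} From now on we use $r=|b|^2y_\theta/y$, which solves
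\begin{equation}\label{ric2}
r_\theta=\alpha^{-2}\beta b_2-r^2/|b|^2 .
\end{equation}
Take $v_2=(1,-\alpha)$. Then $\beta=-\alpha+O(L^{-2})$, $|b|^2=1+O(\alpha)$, $b'=O(\alpha)$ and $\alpha^{-2}\beta b_2=1+O(f+\alpha)$. Start from $r=1$ at $\tau=-L$. The equation for $r-1$ is damped and has a source $O(f+\alpha)$, so $r=1+O(\alpha)$. We can take $y_2=-\tilde x/\alpha$ with
\[
\tilde x=e^{\theta(1+O(\alpha))}=x+O(\alpha),\qquad \tilde x'=O(\alpha).
\]
Then $\Theta=\beta y_2(1+O(\alpha))>0$. Moreover $y_2v_2\otimes Jv_2=\tilde x\,(1,-\alpha)\otimes(1,\alpha^{-1})$.

{\bf Step 4: the main wave.} Take $v_3=(1,\sigma\alpha)$ with $\sigma\in[\sigma_*,1]$. Then $\beta=\sigma\alpha+O(L^{-2})$. The matrix $I+y_2v_2\otimes Jv_2$ sends $v_3$ to $(B,\alpha S)$, with $\tilde x$ in place of $x$. Applying $E_2$, we get
\begin{equation}\label{b3}
b_1=B+O(\alpha),\qquad b_2/\alpha=S+fB+O(\alpha),\qquad b'=O(\alpha).
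\end{equation}
Solve \eqref{ric2} with the initial value in \eqref{ric}, where $\theta_0=-\alpha L$. As long as $|r-\bar r|\le1$,
\[
(r-\bar r)_\theta=-\frac{r+\bar r}{|b|^2}(r-\bar r)+O(f+\alpha).
\]
For $\theta\le-1$ we have $\bar r\ge\sigma_*/2$, so the equation is damped there. The remaining $\theta$-interval is bounded. A continuity argument gives $r=\bar r+O(\alpha)$ on the whole window. In particular $y>0$ and $\Theta=\beta y(B+O(\alpha))>0$. Also, $y_\theta/y$ is bounded, and it is at least $\sigma_*/8$ for $\theta\le-1$.

Consider the rectangle $(\sigma,\tau)\in[\sigma_*,1]\times[\tau_*-3,\tau_*]$. By \eqref{signs}, $r<0$ on the side $\sigma=\sigma_*$ and $r>0$ on the side $\sigma=1$. On the side $\tau=\tau_*$, \eqref{b3} gives $b_2/\alpha=1+\sigma+O(\alpha)>0$. On the side $\tau=\tau_*-3$ we have $f<\frac18$, $B<4$ and $S\le-1$, so $b_2<0$. By the Poincar\'e--Miranda theorem, $r$ and $b_2$ have a common zero $(\sigma,\tau_\sharp)$. We normalize $y_3(\tau_\sharp)=1$.

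Finally we fix $\alpha$ small and put $\gamma=\alpha\sigma_*/16$. The size bounds follow from the growth rates found above, using \eqref{ode} for $y''$.
\end{proof}

\section{Analysis of the linearized operator}\label{sec:lin}

In this section and the next, $L\le P\le e^{\sqrt L}$. We write $A\lesssim B$ if $A\le P^{C}B$ with an \emph{absolute} exponent $C$. Since $P$ is large, this absorbs all multiplicative constants. Note that $e^{-\gamma L}$ is smaller than any fixed power of $1/P$.

\subsection{Reduction to divergence-free fields}
Assume that
\begin{equation}\label{basic}
T+\|F\|_{C^2L^\infty}+\|g\|_{L^\infty}\lesssim1,\qquad \|\det F-1\|_{C^2L^\infty}\lesssim e^{-L},\qquad \dot F(0)=0 .
\end{equation}
This holds for a $P$-controlled map with error $e^{-L}$. Let $\cL^\circ$ be the operator \eqref{L} with $F^{-1}$ in place of $\adj F$. Then $\|\cL-\cL^\circ\|\lesssim e^{-L}$, with or without the weight $W$. By a Neumann series, one of the two operators has a right inverse of norm $\lesssim1$ if the other does.

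To solve $\cL^\circ\eta=(f_1,f_2)$, put $\eta=F(w-\cR f_1)$ with $w(t)\in L^2_\sigma$. The first equation then holds, and $\dot\eta(0)=0$ is equivalent to $\dot w(0)=0$. The second equation becomes
\begin{equation}\label{red}
\PP F^T(\p_t^2+H^T)Fw=f,
\end{equation}
where $f(t)\in L^2_\sigma$ satisfies $\|f(t)\|_{L^2}\lesssim\sum_{j\le2}\|\p_t^jf_1(t)\|_{L^2}+\|f_2(t)\|_{L^2}$.

\subsection{Coercivity}
The next lemma is the variational argument of \cite{OAI}, with the endpoint conditions of \cite{SWZ,BCH}.

\begin{lemma}\label{lem:coer}
Assume \eqref{basic}. Suppose that $\xi\cdot H(t,a)\xi\le h(t)|\xi|^2$ for all $a$ and $\xi$, where $h\ge0$ and $\int_0^T(T-t)h\,dt\le\frac12$. Then $\cL:\cX\to\cY$ has a right inverse of norm $\lesssim1$.
\end{lemma}
\begin{proof}
Let $w\in H^1(0,T;L^2_\sigma)$ with $w(T)=0$. Then $\|Fw(t)\|^2\le(T-t)\int_0^T\|\p_t(Fw)\|^2$. Hence
\[
\int_0^T\|\p_t(Fw)\|^2-\langle H^TFw,Fw\rangle\,dt\ \ge\ \frac12\int_0^T\|\p_t(Fw)\|^2dt\ \gtrsim\ \|w\|_{H^1L^2}^2 .
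\]
The Lax--Milgram theorem gives a weak solution of \eqref{red}. The operator $\PP F^TF$ has an inverse of norm $\lesssim1$ on $L^2_\sigma$. The equation therefore gives $w\in H^2L^2$, and then $\|w\|_{C^2L^2}\lesssim\|f\|_{C^0L^2}$. The natural boundary condition is $\PP F^TF\dot w(0)=0$, so $\dot w(0)=0$.
\end{proof}

\subsection{A right inverse with an exponential weight}

\begin{lemma}\label{lem:green}
Let $\mathcal A$ be a bounded self-adjoint operator and let $\mu>0$. Then $\p_\tau^2+\mathcal A$ has a fundamental solution $\mathcal K$ with $\mu\|\mathcal K(\tau)\|+\|\mathcal K'(\tau)\|\le2e^{\mu\tau}$ for all $\tau\ne0$.
\end{lemma}
\begin{proof}
By the spectral theorem we may take $\mathcal A$ to be a real number $\lambda$. If $\lambda\ge-\mu^2$, let $\mathcal K=\mathbf 1_{\tau>0}\sin(\sqrt\lambda\,\tau)/\sqrt\lambda$. If $\lambda<-\mu^2$, let $\mathcal K=-e^{-\sqrt{|\lambda|}\,|\tau|}/(2\sqrt{|\lambda|})$.
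\end{proof}

We now make the following assumption, in which $C_1$ is a fixed constant. It affects only how large $L$ must be.
\begin{enumerate}
\item[(A)] $X$ is $P$-controlled with error $e^{-L}$. We have $1\le\nu\le P$, $|F_0|+|\nabla F_0|\le P^3$ and $|\det F_0-1|\le e^{-L/2}$. Moreover $|G|\le M$, $|G_1|\le L^{-2}$, and on the window
\[
[E-I]_2\le C_1\epsilon(\tau),\qquad \epsilon(\tau):=L^{-2}+e^{\gamma\tau}.
\]
\end{enumerate}

\begin{lemma}\label{lem:weight}
Under {\rm(A)}, $\cL:\cX_W\to\cY_W$ has a right inverse of norm $\lesssim1$.
\end{lemma}
\begin{proof}
It suffices to treat $\cL^\circ$. We first solve \eqref{red} on the window, with no boundary conditions. Let $\PP_\cV$ be the orthogonal projection onto the closed subspace $\cV=F_0L^2_\sigma$. Write $Fw=E\xi$ with $\xi(\tau)\in\cV$. Then \eqref{red} is equivalent to
\[
\PP_\cV E^T\big((E\xi)''+\nu^{-2}H^TE\xi\big)=\nu^{-2}\PP_\cV F_0^{-T}f .
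\]
The matrices $E$ and $E^{-1}$ are bounded independently of $P$, and
\[
\nu^{-2}H=e_2\otimes E^{-T}G-E''E^{-1}=G_2\,e_2\otimes e_2+O(\epsilon(\tau)).
\]
After inverting $\PP_\cV E^TE$ on $\cV$, the equation reads
\[
\xi''+\mathcal A\xi=\mathcal B_0\xi+\mathcal B_1\xi'+\tilde f,\qquad \mathcal A=\PP_\cV\,G_2\,e_2\otimes e_2 .
\]
Here $\mathcal A$ is self-adjoint on $\cV$, $\|\mathcal A\|\le M$, $\|\mathcal B_j(\tau)\|\le C\epsilon(\tau)$ and $\|\tilde f\|\lesssim\|f\|$. The constant $C$ does not depend on $L$ or $P$.

On $[-L,-C_2]$, convolve with the kernel of Lemma~\ref{lem:green} for $\mu=\gamma$. In the norm $\sup e^{-\gamma\tau}(\|\xi\|+\|\xi'\|)$, the terms with $\mathcal B_j$ define an operator of norm at most $C\int_{-L}^{-C_2}\epsilon\,d\tau$. This is less than $\frac12$ for a large constant $C_2$ and large $L$. We obtain a solution on $[-L,-C_2]$. We continue it as a solution of a linear ODE to $[-C_2,\tau_1]$, which costs a constant factor. This gives $\eta$ with $\cL^\circ\eta=(f_1,f_2)$ on the window, and with weighted norm $\lesssim\|(f_1,f_2)\|_{\cY_W}$.

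Let $\vartheta(\tau)$ be a smooth cutoff that vanishes for $\tau\le-L+\frac12$ and equals $1$ for $\tau\ge-L+1$. The remainder $(f_1,f_2)-\cL^\circ(\vartheta\eta)$ belongs to $\cY$ and vanishes for $\tau\ge-L+1$. Its unweighted norm is therefore $\lesssim e^{-\gamma L}\|(f_1,f_2)\|_{\cY_W}$. We remove it with the right inverse provided by (C2). Since $W\ge e^{-\gamma L}$, this last correction also satisfies the weighted bound.
\end{proof}

\subsection{Gluing right inverses}
Let $\chi_0$ be a radial bump with $0\le\chi_0\le1$, equal to $1$ on $B_1$ and supported in $B_2$. For $r,\varkappa>0$ set
\[
\Xi=\chi_0(a/r)\,(1-\chi_0(D/\varkappa)).
\]
As operators on $L^2$, with $c$ denoting multiplication by a function,
\begin{equation}\label{comm}
\|[\cR,\Xi]\|\le\frac C{r\varkappa},\qquad \|[c,\Xi]\|\le\frac{C\|\nabla c\|_{L^\infty}}{\varkappa},\qquad \|c\,\chi_0(D/\varkappa)\|+\|\chi_0(D/\varkappa)c\|\le C\varkappa\|c\|_{L^2}.
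\end{equation}
The first bound follows on the Fourier side from $\big|\frac k{|k|}-\frac{k'}{|k'|}\big|\le2\frac{|k-k'|}{|k'|}$. The second follows from the first moment of the kernel of $\chi_0(D/\varkappa)$, and the third from Bernstein's inequality.

\begin{lemma}\label{lem:glue}
Let $\cL,\cL_1,\cL_2$ be of the form \eqref{L}, with coefficients bounded by $Q$. Suppose that $\cL_1,\cL_2$ have right inverses $R_1,R_2$ of norm at most $Q$. Suppose also that corresponding coefficients satisfy, at all times,
\[
\|c\,\Xi-\Xi c_1\|+\|c(1-\Xi)-(1-\Xi)c_2\|\le\epsilon .
\]
If $Q\epsilon+Q^2/(r\varkappa)$ is smaller than an absolute constant, then $\cL$ has a right inverse of norm at most $6Q$.
\end{lemma}
\begin{proof}
Both $\cL\Xi-\Xi\cL_1$ and $\cL(1-\Xi)-(1-\Xi)\cL_2$ have norm $O(\epsilon+Q/(r\varkappa))$. Hence $\cL(\Xi R_1+(1-\Xi)R_2)$ is within $\frac12$ of the identity.
\end{proof}

\section{Estimates on the nonlinear terms}\label{sec:nl}

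\begin{proposition}[Adding a layer]\label{prop:layer}
There is an absolute constant $C_*\ge2$ with the following property. Assume {\rm(A)}, and let $(v,y)$ be an admissible wave of size $P^2$. Then there is a map $X^+=X+\eta$ that is $P^{C_*}$-controlled with error $e^{-P}$, such that:
\begin{enumerate}
\item[(i)] $\hat\eta$ is supported in $|k|\le P^{C_*}$, and $\|\eta\|_{\cX_W}+\|\eta\|_{C^0L^\infty}\le P^{-1}$.
\item[(ii)] There is a function $\phi(a)$ supported in $|a|\le P^{-1}$, with $\phi(0)=1$ and $|\phi|\le2$, such that $E^+=\nabla X^+F_0^{-1}$ satisfies on the window
\[
[E^+-E(I+y\phi\,v\otimes Jv)]_2\le P^{-10}.
\]
On the support of $\phi$ we have $[E-E(\cdot,0)]_2+|G-G(0)|\le P^{-10}$. Off this support, $|\nabla\eta|+|\nabla\dot\eta|\le P^{-10}$ for all $t\in[0,T]$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use parameters $\delta=P^{-m_0}$ and $\ell=P^{-m}$. The absolute constant $m_0$ is chosen in Step 1, and $m$ is chosen after it. The exponents hidden in $\lesssim$ never depend on $m$.

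{\bf Step 1: the layer and its model.} Fix an even $\chi\in C_c^\infty(-1,1)$ with $0\le\chi\le1=\chi(0)$ and $|\hat\chi(k)|\le Ce^{-|k|^{2/3}}$. Define $\psi\in C_c^\infty(-1,1)$ by
\[
\psi''(x)=\frac{\chi(x/\delta)-\delta\chi(x)}{1-\delta}.
\]
This is possible because the right side is even and has mean zero. We have $\psi''(0)=1$ and $-2\delta\le\psi''\le2$.

Let $\bar v=F_0(0)^{-1}v$ and $n=\bar v/|\bar v|$. Use the coordinates $a_\parallel=n\cdot a$ and $a_\perp=Jn\cdot a$, and set
\[
\Psi=\ell^4\psi\Big(\frac{a_\perp}{\ell^2}\Big)\chi\Big(\frac{a_\parallel}\ell\Big),\qquad \phi=\p_\perp^2\Psi,\qquad w=|\bar v|^2\,(\p_\perp\Psi\;n-\p_\parallel\Psi\;Jn).
\]
Then $\operatorname{div}w=0$, $-2\delta\le\phi\le2$, and
\[
\|\p_\perp\Psi\|_{L^2}\le C\ell^{7/2},\qquad \|\p_\parallel\Psi\|_{L^2}\le C\ell^{9/2},\qquad |\nabla w-\phi\,\bar v\otimes J\bar v|\lesssim\ell .
\]
A subscript $c$ denotes evaluation at $a=0$, so that $b=F_c\bar v$. Let $\tilde y=\vartheta y$, with $\vartheta$ as in Lemma~\ref{lem:weight}, extended by zero to $[0,t_0]$. Define
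\[
\eta_0=\tilde y\,F_c\,w,\qquad F^\flat=F_c+\tilde y\phi\,b\otimes J\bar v,\qquad g^\flat=g_c .
\]
Since $H_cb=-\ddot b-\nu^2\beta e_2$, we have
\[
\p_t^2(\tilde yb)+\tilde yH_cb=\nu^2\tilde Z,
\]
where $\tilde Z$ is the vector \eqref{Z} formed with $\tilde y$. For $\tau\ge-L+1$, \eqref{ode} gives $\tilde Z=\Theta\,Jb/|b|^2$. For $\tau\le-L+1$ we have $|\tilde Z|\lesssim e^{-2\gamma L}$.

Note that $\det F^\flat=\det F_c$, $F^\flat\bar v=b$, and $e_2\otimes g^\flat-\ddot F^\flat=H_cF^\flat-\nu^2\phi\,\tilde Z\otimes J\bar v$. The matrix $H$ of the pair $(F^\flat,g^\flat)$ is therefore
\[
H^\flat=H_c-\frac{\nu^2\phi}{\det F_c}\,\tilde Z\otimes Jb .
\]
We have $0\le\Theta\lesssim1$ and $\phi\ge-2\delta$. So we can fix $m_0$ such that, as quadratic forms,
\begin{equation}\label{Hflat}
H^\flat(t,a)\le\mathfrak h(t)+P^{-4}.
\end{equation}
By (C3) and Lemma~\ref{lem:coer}, the operator $\cL^\flat$ of $(F^\flat,g^\flat)$ has a right inverse of norm $\lesssim1$.

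{\bf Step 2: the linear error.} We claim that
\begin{equation}\label{wkb}
\|\cL\eta_0\|_{\cY_W}\lesssim\ell^{9/2}.
\end{equation}
On the support of $w$, the coefficients of $\cL$ differ from their values at $a=0$ by $\lesssim\ell$. So we may freeze them. The first component of $\cL\eta_0$ then vanishes, because $\operatorname{div}w=0$. The second is $\cR\times\mathsf Mw$, where
\[
\mathsf M(t)=F_c^T(\p_t^2+H_c^T)(\tilde yF_c),\qquad |\mathsf M|\lesssim W,\qquad \bar v\cdot\mathsf M\bar v=\nu^2\,b\cdot\tilde Z .
\]
The last quantity is $\lesssim\ell W$. Thus, up to terms of norm $\lesssim\ell^{9/2}W$, the field $\mathsf Mw$ is a multiple of $\p_\perp\Psi\,Jn=\nabla\Psi-\p_\parallel\Psi\,n$. Since $\cR\times\nabla\Psi=0$, this proves \eqref{wkb}.

{\bf Step 3: Gevrey norms.} Put
\[
q(k)=\ell|k_\parallel|+\ell^2|k_\perp|,\qquad d(k)=\sqrt{\delta q(k)},
\]
and write $\|f\|_d$ for the norm of $e^{d(D)}f$ in $\cX_W$ or $\cY_W$. The function $d$ is subadditive, and $2d\le\sqrt{|k|/P}$. Hence $\cL$ has norm $\lesssim1$ for both $\|\cdot\|_d$ and $\|\cdot\|_{2d}$.

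For a coefficient $c$, the operator $e^{d(D)}c\,e^{-d(D)}-c$ has a Fourier kernel bounded by $(e^{d(k-k')}-1)|\hat c|(k-k')$. By (C1) its norm is $\lesssim\ell^{1/2}$. Lemma~\ref{lem:weight} and a Neumann series then show that $\cL$ has a right inverse $R$ of norm $\lesssim1$ for $\|\cdot\|_d$.

The decay of $\hat\chi$ gives $\|\eta_0\|_{2d}\lesssim\ell^{7/2}$. Interpolating with \eqref{wkb}, and using (C1), we find
\begin{equation}\label{src}
\|\cL\eta_0\|_d+\|\cE(X)\|_d\lesssim\ell^4 .
\end{equation}

Let $N=16P^2/\delta$, and let $\Pi$ be the Fourier projection onto $\{q\le N\}$. We claim that
\begin{equation}\label{bil}
\|\cN(\Pi\xi,\Pi\tilde\xi)\|_d\lesssim\ell^{-3}\|\xi\|_d\|\tilde\xi\|_d .
\end{equation}
Let $f,h$ have spectrum in $\{q\le N\}$. The Fourier transform of $|D|^{-1}\{f,h\}$ is supported in $\{q\le2N\}$, and it is bounded by $C\int\frac{|k'\wedge k|}{|k|}|\hat f(k')||\hat h(k-k')|\,dk'$. Here
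\[
\frac{|k'\wedge k|}{|k|}\le\mathfrak s(k):=N\ell^{-2}\frac{|k_\parallel|}{|k|}+N\ell^{-1}.
\]
Since $\int k_\parallel^2|k|^{-2}dk_\perp=\pi|k_\parallel|$, the norm of $\mathfrak s$ in $L^2(\{q\le2N\})$ is at most $CN^2\ell^{-3}$. The Cauchy--Schwarz inequality in $k'$ and the subadditivity of $d$ give
\[
\|e^{d(D)}|D|^{-1}\{f,h\}\|_{L^2}\le CN^2\ell^{-3}\|e^{d(D)}f\|_{L^2}\|e^{d(D)}h\|_{L^2}.
\]
As $W^2\le CW$, \eqref{bil} follows.

{\bf Step 4: the correction.} Consider the map
\[
\eta_1\mapsto-R\big(\cE(X)+\cL\eta_0+\cN(\Pi(\eta_0+\eta_1),\Pi(\eta_0+\eta_1))\big).
\]
By \eqref{src} and \eqref{bil}, for large $m$ it preserves a ball of radius $P^C\ell^4$. Its Lipschitz constant there is $\lesssim\ell^{-3}\ell^{7/2}=\ell^{1/2}$. Let $\eta_1$ be the fixed point, and put $\eta=\Pi(\eta_0+\eta_1)$. Then
\[
\cE(X+\eta)=-\cL(1-\Pi)(\eta_0+\eta_1).
\]
Choose $C_*$ so large that $P^{C_*}\ge N\ell^{-2}$. Then $\sqrt{|k|/P^{C_*}}\le d(k)/2$ for all $k$, while $d\ge4P$ on $\{q>N\}$. The error of $X^+$ is therefore $\lesssim e^{-2P}$, and so it is at most $e^{-P}$.

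The set $\{q\le N\}$ has area $\lesssim\ell^{-3}$, and $|k|\le N\ell^{-2}$ on it. Bernstein's inequality gives
\[
\|\eta\|_{C^2L^\infty}\lesssim\ell^2,\qquad \|\nabla\eta\|_{C^2A_{P^{C_*}}}\lesssim1,\qquad \|\nabla\Pi\eta_1\|_{C^2L^\infty}\lesssim\ell^{-2}\ell^{-3/2}\ell^4=\ell^{1/2}.
\]
This yields (i) and (C1) for $X^+$, after enlarging $C_*$. The term $\nabla(1-\Pi)\eta_0$ is $O(e^{-P})$, so
\begin{equation}\label{Fplus}
\|\nabla X^+-F-\tilde y\phi\,b\otimes J\bar v\|_{C^2L^\infty}\lesssim\ell^{1/2}.
\end{equation}
On the support of $\phi$ we may freeze $F$, $F_0$ and $g$ at $a=0$, with errors $\lesssim\ell$. Since $F_0(0)^{-T}J\bar v=Jv/\det F_0(0)$, (ii) follows for large $m$.

{\bf Step 5: conditions (C2) and (C3).} By \eqref{Fplus} and \eqref{Hflat}, the function $\mathfrak h$ increases by at most $2P^{-4}$. The integral in (C3) increases by at most $P^{-2}\le P^{-1}-P^{-C_*}$, so (C3) holds for $X^+$.

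Let $c$ be a coefficient of $\cL$. The corresponding coefficient of $\cL^\flat$ is $c(0)+c_\phi$, where $c_\phi$ is a multiple of $\phi$ with $|c_\phi|\lesssim1$ and $\|c_\phi\|_{L^2}\lesssim\ell^{3/2}$. By \eqref{Fplus}, the corresponding coefficient for $X^+$ is $c+c_\phi$, up to an error $\lesssim\ell^{1/2}$. Take $r=\ell^{1/2}$ and $\varkappa=\ell^{-1}$ in $\Xi$. By \eqref{comm}, up to operators of norm $\lesssim\ell^{1/2}$,
\[
c\,\Xi=\Xi\,c=\Xi\,c(0),\qquad c_\phi\,\Xi=\Xi\,c_\phi=c_\phi .
\]
Lemma~\ref{lem:glue} applies with $\cL_1=\cL^\flat$, $\cL_2=\cL$, $Q\lesssim1$ and $\epsilon\lesssim\ell^{1/2}$. It gives (C2).
\end{proof}

\section{Construction of the singular solution: a general framework}\label{sec:con}

We fix $\kappa=12C_*+1$ and $\kappa_1=\kappa C_*^3$. In this section, constants may depend on $M$ but not on $L$.

\subsection{From one ready state to the next}

\begin{proposition}\label{prop:step}
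Let $X$ be $L$-ready at time $t_0$ with rate $\nu$, and put $L_+=L^{\kappa C_*^2/12}$. Three applications of Proposition~\ref{prop:layer} produce a map that is $L_+$-ready at a time $t_+>t_0$, with a rate $\nu_+\ge c\nu L_+^6$. Its window is contained in that of $X$.

The new map satisfies the definition with room to spare. It is $CL_+^{\kappa-1}$-controlled with error $e^{-2L_+}$, and \eqref{R} holds with $CL_+^{-3}$ and $\frac52$ in place of $L_+^{-2}$ and $M$.
\end{proposition}

\begin{proof}
Let $P_1=L^\kappa$, $P_{i+1}=P_i^{C_*}$ and $K=P_3=L_+^{12}$. We keep $F_0=F(t_0)$ fixed and start from $E_1=E$. Apply Proposition~\ref{prop:layer} with $P=P_1,P_2,P_3$ to the waves
\[
(v_1,y_1),\qquad (v_2,y_2),\qquad (v_3,Ky_3),
\]
where Lemma~\ref{lem:steer} is used for the curves $E_i(\cdot,0)$. By (ii), the curves $E_2(\cdot,0)$ and $E_3(\cdot,0)$ satisfy the hypothesis of that lemma. Also by (ii), assumption (A) holds at each application, with an absolute $C_1$. The final map is $P_4$-controlled with error $e^{-K}$, and $P_4=L_+^{\kappa-1}$.

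We drop the index $3$ from $v,y,\phi$, and put $V=\phi\,v\otimes Jv$. Then $V^2=0$, and in $C^2_\tau$
\begin{equation}\label{E4}
E_4=E_3(I+KyV)+O(K^{-10}),\qquad E_4^{-1}=(I-KyV)E_3^{-1}+O(K^{-7}),
\end{equation}
where $E_3$ and $E_3^{-1}$ are bounded in $C^2_\tau$. Let $t_+$ be the time $\tau=\tau_\sharp$, and set
\[
\nu_+^2=\nu^2K\beta b_1(\tau_\sharp).
\]
Then $\nu_+/\nu$ is comparable to $L_+^6$, and $\nu_+\le L_+^\kappa$. On the new window, $\Delta:=\tau-\tau_\sharp$ lies in $[0,CL_+^{-5}]$. In particular the new window lies inside the old one.

Since $y'$ and $b_2$ vanish at $\tau_\sharp$, equation \eqref{ode} gives
\[
|y''|\le C\Delta,\qquad |y'|\le C\Delta^2,\qquad |y-1|\le C\Delta^3 .
\]
The new matrix $E$ is
\[
E_4(\tau)E_4(\tau_\sharp)^{-1}=E_3(\tau)\big(I+K(y-1)V\big)E_3(\tau_\sharp)^{-1}+O(K^{-6}).
\]
It differs from $I$ by $O(\Delta+K\Delta^3)=O(L_+^{-3})$. In the new time variable, its first two derivatives are
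\[
O\big(L_+^{-6}(1+K\Delta^2)\big)=O(L_+^{-4}),\qquad O\big(L_+^{-12}(1+K\Delta)\big)=O(L_+^{-5}).
\]
Finally, at $\tau_\sharp$ we have, by \eqref{E4} and (ii),
\[
E_4^{-T}G=-K\phi\,(v\cdot G)E_3^{-T}Jv+O(1)=K\phi\,\beta\,Jb+O(1)=-K\phi\,\beta b_1e_2+O(1).
\]
The new $G$ is $(\nu/\nu_+)^2$ times this vector, that is, $-\phi\,e_2+O(K^{-1})$. This proves \eqref{R}.
\end{proof}

\subsection{Passing to the limit}

\begin{theorem}\label{thm:general}
Let $X_0$ be $L$-ready at time $t_0$, with window $[t_0,T]$ and $L$ large. Then there are $T_*\in(t_0,T]$ and a solution $X$ of $\cE(X)=0$ on $[0,T_*)$, with $\dot X(0)=0$, that forms a point singularity at $T_*$. With $s_0=2\kappa_1$, it satisfies
\begin{equation}\label{close}
\big\|e^{|D|^{1/s_0}}(X-X_0)\big\|_{C^2([0,t_0];L^2)}\le e^{-\gamma L/2}.
\end{equation}
\end{theorem}

\begin{proof}
Iterating Proposition~\ref{prop:step} gives $L_n$-ready maps $X_n$ with rates $\nu_n$. Their windows $[t_n,T_n]$ are nested and shrink to a point $T_*$. By (i), the increment $X_{n+1}-X_n$ has spectrum in $|k|\le L_n^{\kappa_1}$. Since $W=e^{-\gamma L_n}$ on $[0,t_n]$,
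\[
\big\|e^{|D|^{1/s_0}}(X_{n+1}-X_n)\big\|_{C^2([0,t_n];L^2)}\le e^{\sqrt{L_n}-\gamma L_n}.
\]
So $X_n$ converges in $C^2([0,t];H^\infty)$ for each $t<T_*$. The limit $X$ satisfies $\cE(X)=0$ and \eqref{close}. On $[0,t_n]$ it is within $Ce^{-\gamma L_n/2}$ of $X_n$ in $C^2_tC^1_a$. This is negligible against all powers of $L_n$.

By \eqref{R},
\[
\nabla\rho(t_n,X(t_n,0))=F(t_n,0)^{-T}g(0)=-\nu_n^2(e_2+o(1)),
\]
and $\nu_n\to\infty$. For $t\in[t_n,t_{n+1}]$, use the notation of the $n$-th step. By \eqref{E4}, at the label $a=0$,
\[
\nabla u=\dot FF^{-1}=\nu\big(Ky'\,b\otimes Jb+O(1)\big),\qquad \omega=\nu\big(K|b|^2y'+O(1)\big).
\]
As $y$ goes from $o(1)$ to $1$ and $|b|\ge\frac12$, we get $\int_{t_n}^{t_{n+1}}\|\omega\|_{L^\infty}dt\ge K/8-CL_n$. This tends to infinity.

By (i), $X_n$ converges uniformly on $[0,T_*]\times\R^2$, so $X$ is continuous up to $T_*$. By (ii), $F$ and $\dot F$ remain bounded on $\{|a|\ge r\}$ for each $r>0$. Hence $\nabla u$ and $\nabla\rho$ are bounded outside every neighborhood of $x_*=X(T_*,0)$.
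\end{proof}

\subsection{Proof of Theorems~\ref{thm:1} and~\ref{thm:2}}

For Theorem~\ref{thm:2}, translate and rescale so that $\bar\rho'(0)=-1$, and take $\varrho=\bar\rho(a_2)$. Then $\cE(\id)=0$.

For Theorem~\ref{thm:1}, take $\Upsilon(x)=-\frac12x^2\chi(x)$, with $\chi$ as in Section~\ref{sec:nl}, and
\[
\varrho=\Upsilon'(a_2)\chi(a_1/\Lambda),\qquad \Lambda=e^{3L}.
\]
Then $\cE(\id)=(0,-|D|^{-1}\p_1\varrho)$ and $\p_1\varrho=\p_2\big(\Lambda^{-1}\Upsilon(a_2)\chi'(a_1/\Lambda)\big)$. The error is therefore $O(\Lambda^{-1/2})\le e^{-L}$.

In both cases $g(0)=-e_2$, $|g_1|\le Ce^{-3L}$, and $\|g\|_{A_{L^\kappa}}$ is bounded independently of $L$. We choose $M$ accordingly, and claim that $X_0=\id$ is $L$-ready at $t_0=0$ with rate $1$. Conditions (C1) and \eqref{R} are clear. So is (C3), since $H(t,0)=-e_2\otimes e_2$.

For (C2), equation \eqref{red} reads $\ddot w+\mathcal Aw=f$ with $\mathcal A=\PP g_2\,e_2\otimes e_2$, up to an operator of norm $O(e^{-3L})$. Extend $f$ evenly to $[-T,T]$, solve by Lemma~\ref{lem:green} with $\mu=1/T$, and take the even part. This gives a right inverse of norm $O(L^2)$.

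Theorem~\ref{thm:general} now gives a point singularity at a time $T_*\le L+\tau_1$. The data are $u_0=0$ and $\rho_0=\varrho\circ\Phi^{-1}$, where $\Phi=X(0)$ is an area-preserving diffeomorphism. If $\varrho$ has compact support, so does $\rho_0$.

By \eqref{close}, $\|\nabla^j(\Phi-\id)\|_{L^2\cap L^\infty}\le e^{-\gamma L/2}C^{j+1}(j!)^{s_0}$. Gevrey bounds are preserved under inversion and composition \cite{Kom}. So $f=\rho_0-\varrho$ satisfies $\|\nabla^jf\|_{L^\infty}\le C^{j+1}(j!)^{s_0}$, with $C$ independent of $L$. Also $\|f\|_{H^3}\le Ce^{-\gamma L/2}$. The inequality $\|\nabla^jf\|_{L^\infty}\le C^{j+1}\|f\|_{L^\infty}^{1/2}\|\nabla^{2j}f\|_{L^\infty}^{1/2}$ then gives
\[
\|\rho_0-\varrho\|_{\mathcal G^s}\le Ce^{-\gamma L/4},\qquad s:=s_0+1 .
\]
This proves Theorem~\ref{thm:1}. Taking $L=C\log(1/\varepsilon)$ proves Theorem~\ref{thm:2}; the lower bound on $T_*$ was explained after its statement.\qed

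\section{Proof of Theorem~\ref{thm:3}}\label{sec:dense}

In this section we delete the conditions $\dot X(0)=0$, $\dot F(0)=0$, $\dot\eta(0)=0$ and $\dot f_1(0)=0$ from all definitions and statements. They served only to keep the fluid initially at rest, and the proofs hold without them. Let $\varrho$ and $X_n$ be as in the proof of Theorem~\ref{thm:1}, carried out in this setting. They are fixed once and for all, and are defined on subintervals of $[0,T_0]$.

\subsection{Reduction}
Data with compactly supported Fourier transform are dense. Fix such a datum $(u^b_0,\rho^b_0)$. We may assume that its solution is global, since otherwise there is nothing to prove. For each $m$ we will find data that blow up and lie within distance $C_m$ in $H^m$ of a translate of $(u^b_0,\rho^b_0)$, where \emph{$C_m$ does not depend on $(u^b_0,\rho^b_0)$}. This is enough. Indeed, apply it to $(\Lambda u^b_0,\Lambda^2\rho^b_0)$, undo the translation and the scaling, and let $\Lambda\to\infty$.

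\subsection{Regularity of the background flow}
Let $\id+\zeta^b$ be the flow map of the background solution on $[0,T_0]$. Its operator $\cL$ has a bounded right inverse, because \eqref{red} is a linear ODE with bounded coefficients.

We claim that $e^{c|D|}\zeta^b\in C^2L^2$ for some $c>0$. We use the classical translation trick; compare the Lagrangian formulation in \cite{Inci}. The map
\[
(\zeta,\varrho)\mapsto\big(\cE(\id+\zeta),\ \PP\zeta(0),\ \PP\dot\zeta(0)\big)
\]
is a continuous quadratic polynomial from $C^2H^3\times H^3$ to $C^2H^3\times C^0H^3\times H^3_\sigma\times H^3_\sigma$. Its derivative in $\zeta$ at $(\zeta^b,\rho_0^b)$ is an isomorphism. Indeed, inverting it amounts to the Cauchy problem for \eqref{red} in $H^3_\sigma$, where $\PP F^TF$ is invertible because $F$ is smooth.

By the implicit function theorem, $\zeta$ depends analytically on the data. The translates of $(u_0^b,\rho_0^b)$ depend analytically on the translation vector. By local uniqueness, so do the translates of $\zeta^b$. Cauchy's estimates prove the claim.

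\subsection{Gluing}
For $z\in\R^2$ put
\[
\tilde X=X_n+\zeta^b(t,\cdot-z),\qquad \tilde\varrho=\varrho+\rho_0^b(\cdot-z).
\]
We claim that $\tilde X$ is $L_n$-ready at time $t_n$ with rate $\nu_n$, if first $n$ and then $|z|$ are large. We use the room left by Proposition~\ref{prop:step}. Below, $C_b$ depends on the background but not on $n$ or $z$.

The background adds at most $C_b$ to the norms of $F$ and $g$ in (C1). The residual $\cE(\tilde X)$ is $\cE(X_n)$ plus cross terms. As $|z|\to\infty$ these tend to zero in $\cY$, and they stay bounded with the weight $e^{\sqrt{|D|}}$. By interpolation, (C1) holds. The coefficients at $a=0$ converge to those of $X_n$, which gives (C3) and the last condition in \eqref{R}.

At each label, up to a uniform $o(1)$, the coefficients are those of $X_n$ or those of the translated background. For the latter,
\[
[E-I]_2+|G|\le C_bL_n/\nu_n\le C_bL_n^{-5}.
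\]
This gives the rest of \eqref{R}.

For (C2), write each coefficient as $c^0+c^n+c^b(\cdot-z)$. Here $c^0$ is constant, and $c^n,c^b$ are in $L^2$ and vanish at infinity. Take $\varkappa=r^{-1/2}$ in $\Xi$, and let $|z|\to\infty$ and then $r\to\infty$. By \eqref{comm}, the operators
\[
c^n\Xi-c^n,\qquad \Xi c^n-c^n,\qquad c^b(\cdot-z)\,\Xi,\qquad \Xi\,c^b(\cdot-z)
\]
tend to zero in norm. We apply Lemma~\ref{lem:glue}, with the operators of $X_n$ and of the translated background as $\cL_1$ and $\cL_2$. It gives a right inverse of norm at most $CL_n^{\kappa-1}+C_b\le L_n^\kappa$. The claim is proved.

\subsection{Concluding the argument}
Theorem~\ref{thm:general}, applied to $\tilde X$, gives a solution $X$ that blows up. Its data are $(\dot X(0),\tilde\varrho)\circ X(0)^{-1}$. By \eqref{close}, $X-\tilde X$ and its time derivative are $O(e^{-\gamma L_n/2})$ in $H^{m+3}$ at $t=0$. Moreover $\tilde X(0)=X_n(0)$ converges in $\id+H^\infty$, and $\dot{\tilde X}(0)=\dot X_n(0)+u_0^b(\cdot-z)$.

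Let $|z|\to\infty$ and then $n\to\infty$. The data of $X$ minus $(u_0^b,\rho_0^b)(\cdot-z)$ converge in $H^m$ to the data of the fixed solution $\lim X_n$. We take $C_m$ to be one plus the $H^m$ norm of the latter.\qed

\section{Some closing remarks}

We have not reached real-analytic data, and our exponent $s$ is very large. Heuristically, the Rayleigh--Taylor growth rate at frequency $\lambda$ is at most of order $\sqrt\lambda$. We therefore do not expect any scheme that seeds each layer separately to go below $s=2$. It also remains open whether the stable stratification $\bar\rho=x_2$ has small smooth perturbations that blow up. Our solutions are not self-similar and do not have the symmetries used in \cite{EP}, so the existence of smooth singularities in that geometry is a separate question. Finally, Theorem~\ref{thm:3} says nothing about the stability of blow-up.

\end{document}
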